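\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\N{\mathbb N}\def\Q{\mathbb Q}
\def\K{\mathbb K}\def\kk{\Bbbk}\def\ep{\epsilon}
\def\cA{\mathcal A}\def\cE{\mathcal E}\def\cM{\mathcal M}\def\cN{\mathcal N}
\def\cO{\mathcal O}\def\cL{\mathcal L}\def\mm{\mathfrak m}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}
\DeclareMathOperator{\dn}{dn}\DeclareMathOperator{\Wr}{Wr}\DeclareMathOperator{\vol}{vol}

\title{The semiclassical limit of the periodic focusing\\ nonlinear Schr\"odinger equation for all times}
\author{Claude}
\date{Autonomous unpublished manuscript}

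\begin{document}
\maketitle

\begin{abstract}
We prove that the focusing nonlinear Schr\"odinger equation on the circle has a weak semiclassical limit at all times, past every caustic, for trigonometric and elliptic initial data. The result covers every real trigonometric polynomial, every real elliptic function without real poles, and data with a rapidly varying phase under a condition at the poles. The mass density, the momentum density and the growth exponents of the Zakharov--Shabat system converge as $1/\ep\to\infty$ in a set of density one. For the finite-band potentials $A\dn(x;m)$ they converge as $A=1/\ep$ runs through all the integers. In that case we also find the long-time behavior of the limit: the local spectrum becomes that of a bound-state soliton gas, and the mass density returns to its initial profile. The proof uses no $g$-function and no assumption on the genus. Each subsequential limit is encoded by a family of ultrametric norms, and the discrepancy between two such families is shown to be subharmonic in the spectral parameter.
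\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{Background}

The subject of this paper is the focusing nonlinear Schr\"odinger (NLS) equation with small dispersion and periodic initial data,
\begin{equation}\label{e:nls}
i\ep q_t+\ep^2q_{xx}+2|q|^2q=0,\qquad q(x,0)=q_o(x)\,e^{iS(x)/\ep}.
\end{equation}
Here $q_o$ and $S$ are smooth, $l$-periodic and independent of $\ep$, and $S$ is real with $S(0)=0$. The solution is smooth and global, and its mass $\cM=\int_0^l|q|^2dx$ is conserved. Our main example is
\begin{equation}\label{e:dn}
q_o(x)=\dn(x;m),\qquad S\equiv0,\qquad m\in(0,1),\qquad \ep=1/A .
\end{equation}
Since $Aq(x,At)$ solves the equation with $\ep=1$, the limit $\ep\to0$ is then the large-amplitude limit of the solutions generated by $A\dn(x;m)$. Biondini, Luo, Oregero and Tovbis \cite{BLOT} proved that this potential is finite-band exactly when $A\in\N$, that its genus is $2A-1$, and that its spectrum lies on the real and imaginary axes. They singled out the behavior of the corresponding solutions as $A\to\infty$ as a problem for further study.

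When the Lax operator is self-adjoint, the weak small-dispersion limit is given at all times by a convex variational problem. This is the theory of Lax and Levermore \cite{LL} for the Korteweg--de Vries equation, which was carried over to periodic data by Venakides \cite{Ven} and to the defocusing NLS equation by Jin, Levermore and McLaughlin \cite{JLM}. For \eqref{e:nls} the Lax operator is not self-adjoint and the modulation equations are elliptic. G\'erard \cite{Ger} obtained the limit for analytic data on a time interval before breaking. After breaking, the known results concern the line and rely on nonlinear steepest descent. They include the soliton ensembles of Kamvissis, McLaughlin and Miller \cite{KMM}, the explicit family of Tovbis, Venakides and Zhou \cite{TVZ}, whose solitonless members are treated for all times, the square barrier \cite{JM}, and the vicinity of the gradient catastrophe \cite{BT}. That method needs a system of contours with a prescribed sign structure, which is hard to control globally \cite{KR}. Even for $\operatorname{sech}x$ a new mechanism appears at the second caustic \cite{LM}.

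For periodic data, the semiclassical spectrum was studied in \cite{BO,BOT} and interpreted as that of a soliton or breather gas in \cite{TW,BELOT}. Congy and El \cite{CE} conjecture that slowly varying random data, including periodic data with weak noise, resolve into a bound-state soliton gas at long times. The limit of the periodic problem in the $xt$-plane is stated as an open problem in \cite{BO}. We know of no earlier proof that it exists past the first caustic for a nontrivial periodic datum.

\subsection{Main results}

Equation \eqref{e:nls} is the compatibility condition of the Zakharov--Shabat (ZS) pair
\begin{equation}\label{e:lax}
\ep\phi_x=(-iz\sigma_3+Q)\phi,\qquad
\ep\phi_t=\big(-2iz^2\sigma_3+2zQ+i\sigma_3(|q|^2+\ep Q_x)\big)\phi,\qquad
Q=\begin{pmatrix}0&q\\-\bar q&0\end{pmatrix},
\end{equation}
where $\sigma_3=\operatorname{diag}(1,-1)$. Throughout, $s=1/\ep$, $z=\xi+i\eta$, $P=(x,t)$ and $O=(0,0)$. Let $\Phi(P;z)$ be the fundamental solution with $\Phi(O;z)=\mathbf 1$. It is entire in $z$ and has determinant one. The \emph{growth exponent} between two points is
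\[
\Lambda_\ep(P,P';z)=\ep\log\|T(P,P';z)\|\ge0,\qquad T(P,P';z)=\Phi(P';z)\Phi(P;z)^{-1}.
\]
It is subharmonic in $z$. For $t=t'$ its Riesz measure plays the role of the density of states of the interval $[x,x']$. We also put $q_o^*(y)=\overline{q_o(\bar y)}$ and
\[
B_o=\begin{pmatrix}-iS'/2&q_o\\-q_o^*&iS'/2\end{pmatrix},\qquad
\mm_R[G]=\frac{4R}{\pi}\int_0^\pi G(Re^{i\theta})\sin\theta\,d\theta .
\]

\begin{definition}\label{d:type}
(Data of finite type) The data are of finite type if $q_o\not\equiv0$, $B_o$ is not constant, and:
\begin{enumerate}
\item[(i)] the entries of $B_o$ are trigonometric polynomials of period $l$, or they are elliptic functions without real poles, with a common period lattice containing $l$;
\item[(ii)] at each pole of $B_o$ the leading Laurent coefficient is invertible. For trigonometric polynomials the poles are $y=\pm i\infty$, and the condition concerns the two extreme Fourier coefficients.
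\end{enumerate}
\end{definition}

Condition (ii) is automatic if $q_o$ is real and $S\equiv0$. Thus $1+c\cos x$ with $c\ne0$, the three Jacobi functions, and all nonconstant real trigonometric polynomials are of finite type. No symmetry and no bound on the number of lobes is required. Another example is $q_o=\dn$, $S=c\log\dn$ with $c\ne\pm2$, a periodic analogue of the family in \cite{TVZ}.

\begin{theorem}\label{t:main}
For data of finite type there is a set $\cA\subset(0,\infty)$, with $|\cA\cap(0,L)|/L\to1$ as $L\to\infty$, such that the following hold as $1/\ep\to\infty$ in $\cA$.
\begin{enumerate}
\item For all $P,P'\in\R^2$, $\Lambda_\ep(P,P';\cdot)$ converges in $L^1_{\rm loc}(\C_+)$ to a subharmonic function $\Lambda(P,P';\cdot)$.
\item For every $t\in\R$, the measure $|q(x,t)|^2dx$ converges weakly on $\R/l\Z$ to a measure $\rho_t$. The convergence is locally uniform in $t$. For $0<h<l$ one has, in $L^1(dx)$,
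\begin{equation}\label{e:rho}
\rho_t([x,x+h])=\lim_{R\to\infty}\mm_R\big[\,h\Im z-\Lambda((x,t),(x+h,t);z)\big].
\end{equation}
\item The momentum density $\ep\Im(\bar qq_x)$ converges as a distribution in $(x,t)$.
\end{enumerate}
\end{theorem}

A set of density one need not contain any integer, so the finite-band potentials require a separate statement.

\begin{theorem}\label{t:dn}
For the data \eqref{e:dn}, with any $m\in(0,1)$, statements 1--3 of Theorem~\ref{t:main} hold as $A\to\infty$ through all of $\N$.
\end{theorem}

\begin{theorem}\label{t:long}
Let $\Lambda$ and $\rho_t$ be the limits in Theorem~\ref{t:dn}. As $t\to\pm\infty$, for all $x<x'$,
\begin{equation}\label{e:long}
\Lambda((x,t),(x',t);z)\to\int_x^{x'}\Big|\Im\sqrt{z^2+\dn^2(y;m)}\Big|\,dy\quad\text{in }L^1_{\rm loc}(\C_+),
\end{equation}
and $\rho_t\to\dn^2(x;m)\,dx$ weakly.
\end{theorem}

The Riesz measure of the integrand in \eqref{e:long} is $\eta\,d\eta/\big(\pi\sqrt{\dn^2y-\eta^2}\big)$ on the segment $(0,i\dn y)$. This is the Weyl distribution of a soliton condensate. Theorem~\ref{t:long} is therefore a soliton gas resolution at the level of the local density of states, for data with no noise. It also shows that the gas does not become spatially uniform when $\ep\to0$ is taken before $t\to\infty$.

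After the preliminaries of Section~\ref{s:prelim}, the proof of Theorems~\ref{t:main} and~\ref{t:dn} has the following steps.
\begin{itemize}
\item In Section~\ref{s:wkb} we express the recessive solutions of the ZS system at $t=0$ through finitely many Wronskians with purely exponential asymptotics.
\item In Section~\ref{s:adm} we find sets of values of $1/\ep$ on which monomials in these Wronskians have no accidental cancellation.
\item In Section~\ref{s:norms} we pass to ultrametric limits and prove that determinants of the limiting norms are subharmonic.
\item In Section~\ref{s:unique} we use the maximum principle to show that any two subsequential limits agree.
\item In Section~\ref{s:mass} we recover the densities from the growth exponents.
\end{itemize}
Theorem~\ref{t:long} is proved in Section~\ref{s:long}. One algebraic lemma is left to the Appendix.

Several tools come from other subjects. The triangulations are those of Gaiotto, Moore and Neitzke \cite{GMN} and Bridgeland and Smith \cite{BS}. Ultrametric limits were used for degenerating representations by Parreau \cite{Par} and for WKB problems by Katzarkov, Noll, Pandit and Simpson \cite{KNPS}. The passage to subharmonic limits, and the use of all monomials up to a large degree, follow Eremenko and Sodin \cite{ES} and Steinmetz \cite{Ste} in value distribution theory. Uniqueness by means of a subharmonic distance is modeled on Donaldson \cite{Don}.

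\section{Preliminaries}\label{s:prelim}

Nothing in this section requires the data to be of finite type. We write $W(v,v')$ for the determinant of two vectors in $\C^2$, and $\Wr$ for the Wronskian of scalar functions with respect to $z$.

\subsection{Subharmonic functions}

We use the following facts freely \cite[\S3.2]{H1}. A sequence of subharmonic functions on a domain that is locally bounded above either tends to $-\infty$ locally uniformly or has a subsequence converging in $L^1_{\rm loc}$ to a subharmonic function. For such sequences, convergence in measure to an almost everywhere finite function therefore implies convergence in $L^1_{\rm loc}$. If $u_n\to u$ in $L^1_{\rm loc}$, then $\nabla u_n\to\nabla u$ in $L^1_{\rm loc}$, and $u_n\to u$ in $L^1$ on compact segments and circular arcs. Moreover $\limsup_n\sup_E(u_n-f)\le\sup_E(u-f)$ for $E$ compact and $f$ continuous (Hartogs' lemma). In the maximum principle for functions bounded above, finitely many points, including $\infty$, may be disregarded.

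\subsection{A WKB lemma}

\begin{lemma}\label{l:wkb}
Consider $f'=(s\hat p(\tau)\sigma_3+b(\tau))f$ on $\R$, with continuous coefficients, where $s\in\C$, $\Re(s\hat p)\ge c|s|$ with $c>0$, and $\|b\|\le C$. For $|s|\ge s_o(c,C)$ there are solutions
\[
f_+=e^{\int(s\hat p+b_{11}+b_{12}g_+)}\binom1{g_+},\qquad
f_-=e^{\int(-s\hat p+b_{22}+b_{21}g_-)}\binom{g_-}1,
\]
with $g_\pm=O(1/s)$ uniformly. The functions $g_\pm$ inherit periodicity and holomorphic dependence on parameters from the coefficients. If $b\to0$ at infinity, then $g_\pm\to0$ as $\tau\to\mp\infty$.
\end{lemma}

\begin{proof}
For large $|s|$ the map
\[
g\mapsto\int_{-\infty}^\tau e^{-2s\int_{\tau'}^\tau\hat p}\big(b_{21}+(b_{22}-b_{11})g-b_{12}g^2\big)(\tau')\,d\tau'
\]
is a contraction of the unit ball of bounded continuous functions into a ball of radius $O(1/s)$. Its fixed point is $g_+$. The construction of $g_-$ is symmetric.
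\end{proof}

\subsection{A priori bounds and Floquet solutions}

For a nonzero solution $\phi$ of \eqref{e:lax} put $\nu=(|\phi_1|^2-|\phi_2|^2)/\|\phi\|^2$. The matrices $Q$ and $i\sigma_3(|q|^2+\ep Q_x)$ are skew-Hermitian, so
\begin{equation}\label{e:bloch}
\ep\,\partial_x\log\|\phi\|=\eta\nu,\qquad
\big|\ep\,\partial_t\log\|\phi\|-4\xi\eta\nu\big|\le2|\eta||q|\sqrt{1-\nu^2}.
\end{equation}
For $0<\delta\le l$ there is $x_*\in[x,x+\delta]$ such that the mean of $|q(x_*,\cdot)|$ between $t$ and $t'$ is at most $\sqrt{\cM/\delta}$. Integrating \eqref{e:bloch} from $P$ to $P'$ through $(x_*,t)$ and $(x_*,t')$ gives
\begin{equation}\label{e:apriori}
\Lambda_\ep(P,P';z)\le|\eta|\Big(|x-x'|+2\delta+|t-t'|\big(4|\xi|+2\sqrt{\cM/\delta}\big)\Big).
\end{equation}
Hence $\Lambda_\ep$ is equicontinuous in $(P,P')$, and for $x<x'$
\[
G_\ep(x,x',t;z):=\eta(x'-x)-\Lambda_\ep((x,t),(x',t);z)\ge0\quad\text{in }\C_+ .
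\]

At $t=0$, removing the unitary factor $e^{isS\sigma_3/2}$ from $\phi$ turns the first equation in \eqref{e:lax} into
\begin{equation}\label{e:zs0}
\phi'=sB(y,z)\phi,\qquad B=B_o(y)-iz\sigma_3 .
\end{equation}
For real $x$ let $\kappa(x,z)=\big((z+S'/2)^2+|q_o|^2\big)^{1/2}$ with $\Im\kappa\ge0$, and put
\[
\gamma(z)=\int_0^l\Im\kappa\,dx,\qquad\Omega=\{z\in\C_+:\Im\kappa(x,z)>0\text{ for all }x\}.
\]
The open set $\Omega$ contains all large $z\in\C_+$. For $z\in\Omega$, $B$ has the eigenvalues $\mp i\kappa$, with periodic holomorphic eigenvectors $(z+S'/2+\kappa,-i\bar q_o)^{\rm T}$ and $(-iq_o,z+S'/2+\kappa)^{\rm T}$. We apply Lemma~\ref{l:wkb} in this frame and continue the solutions in $t$. For $z$ in a compact part of $\Omega$ and small $\ep$, this gives solutions $\psi_\pm(P;z)$ of \eqref{e:lax}, holomorphic in $z$, with $\psi_\pm(x+l,t)=\mu^{\pm1}\psi_\pm(x,t)$. Locally uniformly in $z$,
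\begin{equation}\label{e:floq}
\ep\log|\mu|\to\gamma,\qquad
\ep\log\|\psi_\pm(x,0)\|\to\pm\int_0^x\Im\kappa,\qquad
\ep\log|W(\psi_+,\psi_-)|\to0 .
\end{equation}
The projections onto $\psi_\pm(P)$ along $\psi_\mp(P)$ both have norm $e^{sr_\ep(P)}:=\|\psi_+(P)\|\|\psi_-(P)\|/|W(\psi_+,\psi_-)|$. Therefore
\begin{equation}\label{e:split}
\max_\pm\frac{\|\psi_\pm(P')\|}{\|\psi_\pm(P)\|}\le\|T(P,P')\|\le2e^{sr_\ep(P)}\max_\pm\frac{\|\psi_\pm(P')\|}{\|\psi_\pm(P)\|}.
\end{equation}

\begin{lemma}\label{l:large}
There are constants $R_o$ and $C$, depending only on the data, such that the following hold for $z\in\C_+$ with $|z|\ge R_o$ and all small $\ep$. The required smallness is locally uniform in $z$ and independent of $x$ and $t$.
\begin{enumerate}
\item[(i)] $\big|\ep\log\|\psi_\pm(x,t)\|\mp\Im(xz+2tz^2)\big|\le C(1+|x|+|t|)$.
\item[(ii)] If $0<h<l$ and $|z|$ exceeds a constant depending also on $h$, then
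\[
\frac1l\int_0^l\big[G_\ep(x,x+h,t;z)+G_\ep(x+h,x+l,t;z)\big]dx\ge\frac{\eta}{2|z|^2}\Big(\cM-\frac C{|z|}\Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\nu_\pm$ correspond to $\psi_\pm$. By \eqref{e:bloch}, for every $t$,
\[
\int_0^l(1\mp\nu_\pm)\,dx=\delta:=l-\ep\log|\mu|/\eta .
\]
The series $\int_0^l\kappa\,dx=lz+\cM/(2z)+\cdots$ has real coefficients, and $|\Im z^{-j}|\le j\eta|z|^{-j-1}$. So $\delta=\cM/(2|z|^2)+O(|z|^{-3})$ for small $\ep$.

Let $b$ be the difference in (i). Then $b(O)\to0$, the variation of $b$ over a period is $\eta\delta$, and
\[
\int_0^l|b_t|\,dx\le4|\xi|\eta\delta+2\eta\sqrt{2\cM\delta}\le C .
\]
This proves (i).

For (ii), assume $\delta<\min(h,l-h,l/4)$. Outside a subset of the period of measure at most $4\delta$ we have $\nu_+\ge\frac12$ and $\nu_-\le-\frac12$, and there $r_\ep\le\ep\log2$. The variation of $r_\ep$ over a period is at most $2\eta\delta$. Hence $\int_0^lr_\ep\,dx\le l\ep\log2+8\eta\delta^2$. On an interval $[x,x']$ with length between $\delta$ and $l$, the maximum in \eqref{e:split} is attained by $\psi_+$, so
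\[
G_\ep(x,x',t)\ge\eta\int_x^{x'}(1-\nu_+)-r_\ep(x,t)-\ep\log2 .
\]
The left side of (ii) is thus at least $\eta\delta-16\eta\delta^2/l-4\ep\log2$.
\end{proof}

\section{Recessive solutions and WKB triangulations}\label{s:wkb}

From now on the data are of finite type.

\subsection{Recessive solutions}

Let $X$ be the period torus in the elliptic case, and the sphere $\C/l\Z\cup\{\pm i\infty\}$ in the trigonometric case. Let $\hat X$ be the universal cover of the complement of the poles of $B_o$, with base point $y=0$. We identify a solution of \eqref{e:zs0} on $\hat X$ with its value at the base point. The eigenvalues of $B$ are $\pm p$, where
\[
p^2=-(z+S'/2)^2-q_oq_o^* .
\]
Let $\cE$ be the set of $z$ for which $p^2$ has a multiple zero in $y$ or vanishes at $y=0$. The algebraic curve $p^2=0$ is reduced because $q_o\not\equiv0$, and by condition (ii) it has no component on which $z$ is constant. Hence $\cE$ is finite.

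Near a pole we use the coordinate $w=y-y_*$ or $w=e^{\pm2\pi iy/l}$. By condition (ii), $B$ is holomorphically diagonalizable near $w=0$, and each branch of $p\,dy$ has a pole there, of some order $d\ge1$. Its leading coefficient and the corresponding eigenvector $v$ at $w=0$ do not depend on $z$. Let $\zeta(w,z)$ be the termwise primitive of the Laurent series of $p\,dy$. For $s>0$ we single out solutions of the form
\begin{equation}\label{e:rec}
\varphi=e^{s\zeta}(v+o(1)),\qquad w\to0 .
\end{equation}
\begin{itemize}
\item If $d\ge2$, there are $2d-2$ open sectors in which, for one branch of $p$, the leading term of $\zeta$ has negative real part. Fix a branch of $\log w$ in each. There is a unique solution satisfying \eqref{e:rec} in closed subsectors \cite[\S12]{Was}.
\item If $d=1$, choose the branch whose residue $\varrho$ satisfies $\Re(\varrho e^{-i\vartheta})>0$ for $0<\vartheta<\vartheta_o$. Here $\vartheta_o<\pi/4$ is small and the same for all poles. Since $\Re\varrho\ge0$, the Frobenius solution $w^{s\varrho}(v+O(w))$ exists.
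\end{itemize}
These solutions are entire in $z$, since their construction near the pole is uniform for bounded $z$.

An \emph{end} is a component of the preimage in $\hat X$ of one of the sectors if $d\ge2$, or of a small punctured disk if $d=1$. In the second case we fix a branch of $\log w$ on each end. Every end $a$ then carries a solution $\varphi_a$, and we put
\[
\lambda_{ab}(z,s)=W(\varphi_a,\varphi_b).
\]
There are countably many ends. Deck transformations permute the $\varphi_a$, up to integer powers of the numbers $e^{2\pi is\varrho}$.

\subsection{Charts}

\begin{lemma}\label{l:chart}
Every $z_o\notin\cE$ is the center of a disk $U$ for which there is a set of pairs of ends, called edges, with the following properties.
\begin{enumerate}
\item[(i)] The edges form finitely many orbits of the deck group. Every end lies on an edge, and any two edges are joined by a chain of triangles of edges.
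\item[(ii)] There is a sector $\Sigma=\{|s|>s_o,\ |\arg s+\vartheta|<\omega/2\}$ with $\omega>\pi$, containing all large positive $s$, such that for each edge $\lambda_{ab}$ continues holomorphically to $U\times\Sigma$ and
\begin{equation}\label{e:edge}
\lambda_{ab}=e^{sZ_{ab}(z)}\big(c_{ab}(z)+O(1/s)\big)
\end{equation}
uniformly there. Here $Z_{ab}$ and $c_{ab}$ are holomorphic and $c_{ab}$ has no zeros.
\item[(iii)] For one edge, $\ep\log\|\varphi_a(0)\|$ and $\ep\log\|\varphi_b(0)\|$ converge uniformly on $U$, and the limits add up to $\Re Z_{ab}$.
\end{enumerate}
\end{lemma}

\begin{proof}
A $\vartheta$-trajectory is a curve on which $p(y,z_o)\,dy/d\tau=e^{i\vartheta}$ for a branch of $p$. Choose $\vartheta\in(0,\vartheta_o)$ outside a countable set, so that no trajectory joins a zero of $p^2$ to a zero or to $y=0$. The quadratic differential $p^2dy^2$ has simple zeros and poles of order at least two, and has at least one of each. We use the structure theorem for such differentials \cite[\S\S3 and 10.1]{BS}, \cite[\S6]{GMN}. It states that the trajectories issuing from the zeros cut $X$ into finitely many strips and half-planes, that these are swept by trajectories running from a pole to a pole, and that one trajectory from each region gives an ideal triangulation. Its vertices are the double poles and the asymptotic directions at the higher poles. Each of our sectors contains exactly one such direction. Lifting the triangulation to $\hat X$ gives (i).

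Fix an edge $ab$ and a point on its trajectory. The poles attract trajectories, so for small $\delta$ the trajectories through this point with angles $\vartheta'=\vartheta\pm\delta$ also run from $a$ to $b$. Along either of them $p(y,z)/p(y,z_o)\to1$ uniformly as $z\to z_o$. If $U$ is small, $\hat p=p(y,z)\,dy/d\tau$ therefore satisfies $\Re(s\hat p)\ge c|s|$ for $|\arg s+\vartheta'|\le\pi/2-\delta/2$. Diagonalize $B$ along the trajectory by a matrix $\Xi$ that is holomorphic in $z$, and holomorphic and invertible at the two poles. The remainder $-\Xi^{-1}d\Xi/d\tau$ is $O(|dw/d\tau|)=O(|w|^d)$ at the poles, so it is integrable and tends to zero.

Lemma~\ref{l:wkb} now applies. For $s>0$ the solutions that decay as $\tau\to-\infty$ are the multiples of $\Xi f_+$. Comparing with \eqref{e:rec} at the pole gives, at the fixed point of the trajectory,
\[
\varphi_a=e^{s\zeta_a}\big(v_a(z)+O(1/s)\big),\qquad\text{and likewise}\qquad\varphi_b=e^{s\zeta_b}\big(v_b(z)+O(1/s)\big).
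\]
Here $v_a,v_b$ are independent eigenvectors of $B$, and $\zeta_a,\zeta_b$ are the continuations of $\zeta$ from the two ends. This proves \eqref{e:edge}, with $Z_{ab}=\zeta_a+\zeta_b$, in each of the two sectors of $s$. The two continuations agree for large positive $s$. So they have the same $Z_{ab}$ and $c_{ab}$, and they join to a sector of opening $\pi+\delta$. For (iii), take the trajectory through $y=0$ and let $y=0$ be the fixed point.
\end{proof}

We call $U$, with its edges, a \emph{chart}, and we fix countably many charts covering $\C\setminus\cE$. A \emph{monomial} of the chart is a finite product $\prod_e\lambda_e^{n_e}$ over edges, with $n_e\in\Z$ and $\sum n_e=0$. The identity $\lambda_{ab}\varphi_c=\lambda_{ac}\varphi_b-\lambda_{bc}\varphi_a$, applied along chains of triangles, gives the following.

\begin{corollary}\label{c:laurent}
Let $ab$ be an edge of a chart. The coordinates of every $\varphi_c$ in the basis $\varphi_a,\varphi_b$, and all ratios $\lambda_{cc'}/\lambda_{ab}$, are integer combinations of monomials of that chart.
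\end{corollary}

\section{Admissible values of the semiclassical parameter}\label{s:adm}

A sum of monomials could be exponentially smaller than its terms for special values of $s$. The next definition excludes this. We identify functions on an unbounded set $\cA\subset(0,\infty)$ that agree for large $s$.

\begin{definition}\label{d:adm}
(Admissible set) The set $\cA$ is admissible if there is a countable field $\kk_0$ of complex functions on $\cA$, containing the functions $e^{2\pi is\varrho}$, such that as $s\to\infty$ in $\cA$:
\begin{enumerate}
\item[(A1)] $s^{-1}\log|c(s)|$ has a finite limit for every nonzero $c\in\kk_0$;
\item[(A2)] if monomials $f_1,\dots,f_n$ of a chart $U$ are linearly independent over $\kk_0$, then
\[
s^{-1}\log\big|\Wr(f_1,\dots,f_n)/(f_1\cdots f_n)\big|\to0\quad\text{in }L^1_{\rm loc}(U).
\]
\end{enumerate}
\end{definition}

\subsection{General data}

\begin{lemma}\label{l:density}
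There is an admissible set of density one.
\end{lemma}

\begin{proof}
Consider on $U\times\Sigma$ a nonempty finite sum
\begin{equation}\label{e:sum}
F=\sum_je^{sZ_j(z)}a_j(z,s),
\end{equation}
where the $Z_j$ are distinct holomorphic functions and the $a_j\not\equiv0$ are holomorphic and polynomially bounded in $s$, locally uniformly in $z$. We claim that
\begin{equation}\label{e:cesaro}
\frac1L\int_L^{2L}\!\!\int_U\min\Big(1,\big|s^{-1}\log|F|-\max_j\Re Z_j\big|\Big)\,d\xi\,d\eta\,ds\to0\qquad(L\to\infty).
\end{equation}
Fix $z$ outside a discrete set, so that the numbers $Z_j(z)$ are distinct and no $a_j(z,\cdot)$ vanishes identically. If $u\not\equiv-\infty$ is subharmonic and bounded above in a half-plane, then $u(L\,\cdot)/L$ is bounded in $L^1_{\rm loc}$ as $L\to\infty$ \cite[\S16.1]{H2}. A translate of the full sector lies in $\Sigma$, and a power with exponent $\pi/\omega<1$ maps it to a half-plane. Hence $\log|a_j(z,L\varsigma)|=O(L^{\pi/\omega})=o(L)$ in $L^1$, for $\varsigma$ in a complex neighborhood of $[1,2]$. Off finitely many lines the numbers $\Re(\varsigma Z_j(z))$ are distinct. Therefore
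\[
L^{-1}\log|F(z,L\varsigma)|\to\max_j\Re(\varsigma Z_j(z))
\]
in measure. The left side is subharmonic in $\varsigma$ and bounded above, so it converges in $L^1([1,2])$ as well. Integration in $z$ gives \eqref{e:cesaro}.

By a diagonal argument, for any countable family of sums \eqref{e:sum} there is a set $\cA$ of density one along which each $s^{-1}\log|F|$ tends to $\max_j\Re Z_j$ in measure, and hence in $L^1_{\rm loc}(U)$.

Let $\mathcal D$ be the countable ring generated over $\Q$ by the $e^{\pm2\pi is\varrho}$, all the $\lambda_{ab}$, and their $z$-derivatives. By Corollary~\ref{c:laurent}, an element of $\mathcal D$ either vanishes for all large $s$ or has the form \eqref{e:sum} in every chart. A quotient $\Wr(f_1,\dots,f_n)/(f_1\cdots f_n)$ built from monomials is zero or has the form \eqref{e:sum} with the single exponent $Z=0$. Choose $\cA$ for all these functions in all charts. Then $\mathcal D$ is an integral domain. Let $\kk_0$ be the kernel of $\partial_z$ in its fraction field. Its elements are functions of $s$ alone and are quotients of elements of $\mathcal D$, which gives (A1). Elements of a differential field that are linearly independent over the constants have a nonzero Wronskian, which gives (A2).
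\end{proof}

\subsection{The potential $A\dn(x;m)$}

Put $m'=1-m$, and let $K,K'$ be the complete elliptic integrals. For the data \eqref{e:dn} we have $p^2=-(z^2+\dn^2y)$ and $\cE=\{0,\pm i,\pm i\sqrt{m'}\}$. For $z\notin\cE$ let $\cL(z)$ be the period lattice of $z\,d\mathsf x/\mathsf y$ on the elliptic curve
\begin{equation}\label{e:curve}
\mathsf y^2=\mathsf x(\mathsf x-1)(\mathsf x-m')(\mathsf x+z^2).
\end{equation}

\begin{lemma}\label{l:dn}
For the data \eqref{e:dn} the set $\N$ is admissible, with $\kk_0=\Q$. The exponent $Z$ of any monomial satisfies $Z'(z)\in\frac12\cL(z)$.
\end{lemma}

\begin{proof}
At each pole $d=1$ and $\varrho=1$, so $e^{2\pi is\varrho}=1$ on $\N$. Also $B(y+2iK')=\sigma_3B(y)\sigma_3$, and we take the vectors $v$ at the two poles to be related by $\sigma_3$. Up to a sign independent of $s$, the Wronskian of an edge then depends only on the image of the edge in $X'=\C/(2K\Z+2iK'\Z)$.

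On $X'$ the differential $p^2dy^2$ has two zeros and one double pole, so there are three strips. The reflection $y\mapsto-y$ fixes the pole and the points $y_1=0$, $y_2=K$, $y_3=K+iK'$. The trajectory through $y_j$ is symmetric. It cannot end at a zero, since it would then do so in both directions. So $y_j$ lies in a strip, on which the reflection acts as a half-turn with a single fixed point. The three edges are therefore represented by the trajectories through $y_1,y_2,y_3$. Call their Wronskians $\lambda_j$ and their exponents $Z_j$.

We have $\partial_zp=-z/p$, and $p\sim1/w$ at the initial pole. The substitution $\mathsf x=\dn^2y$, $\mathsf y=\frac12p\,d\mathsf x/dy$ maps to \eqref{e:curve}. It sends the initial pole to the point $\infty_+$ where $\mathsf y\sim\mathsf x^2$, and $y_1,y_2,y_3$ to the branch points $\mathsf x_j=1,m',0$. By the symmetry,
\[
Z_j'=-2z\int_{\rm pole}^{y_j}\frac{dy}p=-z\int_{\infty_+}^{\mathsf x_j}\frac{d\mathsf x}{\mathsf y}.
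\]
Thus $Z_1'-Z_3'$ and $Z_2'-Z_3'$ represent distinct nonzero classes in $\frac12\cL/\cL$. In particular they are linearly independent over $\Z$ at every point of the chart.

Every monomial equals $\pm(\lambda_1/\lambda_3)^{n_1}(\lambda_2/\lambda_3)^{n_2}$. Monomials $f_1,\dots,f_n$ that are independent over $\Q$ have distinct pairs $(n_1,n_2)$, so the derivatives of their exponents are distinct at every point. By \eqref{e:edge}, $s^{-n(n-1)/2}\Wr(f_1,\dots,f_n)/(f_1\cdots f_n)$ tends locally uniformly to the Vandermonde determinant of these derivatives. This gives (A2), and (A1) is trivial.
\end{proof}

To prove Theorems~\ref{t:main} and~\ref{t:dn}, it remains to establish statements 1--3 for an arbitrary admissible set $\cA$. We fix such a set.

\section{Ultrametric limits and subharmonic determinants}\label{s:norms}

\subsection{The limiting seminorms}

Fix a nonprincipal ultrafilter $\mathfrak u$ on $\N$, and let $s_n=1/\ep_n\to\infty$ in $\cA$. Consider sequences $f=(f_n)$ of holomorphic functions on a disk $U$ such that $\ep_n\log|f_n|$ is locally bounded above. Along $\mathfrak u$ these functions tend to $-\infty$ or converge in $L^1_{\rm loc}$ to a subharmonic function. We denote the limit by $z\mapsto\log|f|_z$. By Hartogs' lemma, at every point,
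\begin{equation}\label{e:semi}
\log|f|_z=\lim_{\delta\to0}\lim_{\mathfrak u}\ep_n\log\sup_{|z'-z|<\delta}|f_n(z')| .
\end{equation}
Subharmonic functions that agree almost everywhere are equal. Using this and Cauchy's estimate, we get for every $z\in U$
\[
|fg|_z=|f|_z|g|_z,\qquad|f+g|_z\le\max(|f|_z,|g|_z),\qquad|f'|_z\le|f|_z .
\]
Let $\cO(U)$ be the ring of such sequences modulo those with $|f|_z\equiv0$. It is an integral domain. For vectors and matrices, $\|\cdot\|_z$ is the maximum over the entries.

The sequences that do not depend on $z$ form an ultrametric field $\kk$, known as Robinson's asymptotic field. It contains $\kk_0$. We shall compare $(s_n)$ with a second sequence $\tilde s_n\to\infty$ in $\cA$, whose objects carry a tilde. The following lemma is proved in the Appendix.

\begin{lemma}\label{l:iso}
The field $\kk$ is spherically complete and $|\kk^\times|=(0,\infty)$. There is an isometric isomorphism $\kk\to\tilde\kk$ that is the identity on $\kk_0$.
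\end{lemma}

All norms below are ultrametric. We recall some linear algebra in finite dimensions over a spherically complete field \cite[\S\S1--2]{BE}. A basis is \emph{orthogonal} for a norm $\alpha$ if $\alpha(\sum c_iv_i)=\max|c_i|\alpha(v_i)$. Any two norms have a common orthogonal basis. Exterior powers and tensor products carry induced norms, for which products of orthogonal basis vectors are orthogonal and have the product of the norms. The norm of a pure tensor is the product of the norms of its factors, and
\begin{equation}\label{e:wedge}
\alpha(v_1\wedge\dots\wedge v_j)=\inf_{g\in SL_j(\kk)}\prod_i\alpha\big((gv)_i\big).
\end{equation}
The norm on the top exterior power is multiplicative with respect to a subspace and its quotient.

\subsection{Two subharmonicity lemmas}

\begin{lemma}\label{l:gram}
Let $v_1,\dots,v_j\in\cO(U)^2$ and define $\|v_1\wedge\dots\wedge v_j\|_z$ by \eqref{e:wedge}, the exterior product being taken over $\kk$. Its logarithm is subharmonic in $z$, or identically $-\infty$.
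\end{lemma}

\begin{proof}
Call the logarithm $u(z)$. Let $\Gamma_n(z,\delta)$ be the Gram determinant of the $n$-th terms of $v_1,\dots,v_j$ in $L^2(\{|z'-z|<\delta\};\C^2)$. It increases with the disk. After translation of the disk to the origin, it is the squared norm of a holomorphic function of $z$ with values in a Hilbert space. So $\frac12\ep_n\log\Gamma_n(z,\delta)$ is subharmonic in $z$. Let $u_\delta$ be its pointwise limit along $\mathfrak u$, and $u_\delta^*$ its subharmonic limit. Then $u_\delta\le u_\delta^*\le u_{2\delta}$.

Hadamard's inequality and \eqref{e:semi} give $\inf_\delta u_\delta\le u$. Conversely, fix $z$ and $\delta$, and diagonalize the Gram matrices by $g_n\in SU(j)$. Then $g=(g_n)\in SL_j(\kk)$, and $\Gamma_n^{1/2}$ is the product of the $L^2$ norms of the $n$-th terms of the $(gv)_i$. Up to constants, these norms dominate the suprema over the disk of radius $\delta/2$. Hence $u(z)\le u_\delta(z)$. So $u$ is the decreasing limit of the subharmonic functions $u_\delta^*$.
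\end{proof}

Gram determinants cannot be formed from two sequences with different scales. The next lemma supplies what is needed in that case.

\begin{lemma}\label{l:two}
Let $\alpha_z$ and $\tilde\alpha_z$, $z\in U$, be norms on a $\kk$-space $E$ of finite dimension $n$. Suppose that $\log\alpha_z(v_1\wedge\dots\wedge v_j)$ and $\log\tilde\alpha_z(v_1\wedge\dots\wedge v_j)$ are subharmonic for all independent $v_1,\dots,v_j$. Put $\cN_z=\max(\alpha_z,\tilde\alpha_z)$. Then $F(z)=\log\cN_z(v_1\wedge\dots\wedge v_n)$ is subharmonic for every basis of $E$.
\end{lemma}

\begin{proof}
By \eqref{e:wedge}, $F$ is upper semicontinuous. Suppose it is not subharmonic. Then on some disk $F$ exceeds a harmonic function that dominates it on the boundary. Adding a small multiple of $|z|^2$ to the difference and taking a maximum point, we find $z_o$ and a smooth function $H$ with $\Delta H<0$, $F\le H$ near $z_o$, and $F(z_o)=H(z_o)$.

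A change of basis adds a constant to $F$. So we may take the $v_i$ orthogonal for both norms at $z_o$, with $\cN_{z_o}(v_i)=1$. Then $F(z_o)=H(z_o)=0$. Let $I=\{i:\tilde\alpha_{z_o}(v_i)<1\}$, and write $v_J=\bigwedge_{i\in J}v_i$. The function
\[
u(z)=\log\alpha_z(v_I)+\log\tilde\alpha_z(v_{I^c})
\]
is subharmonic, and $u(z_o)=0$. Consider
\[
\Theta=\sum_{|J|=|I|}\operatorname{sgn}(J,J^c)\,v_J\otimes v_{J^c},
\]
measured with $\alpha_z$ in the first factor and $\tilde\alpha_z$ in the second. This tensor is unchanged when $SL_n(\kk)$ acts on the basis. By \eqref{e:wedge} its norm is therefore at most $e^{F(z)}$. If $J\ne I$, then $J^c$ meets $I$. By upper semicontinuity there is $c>0$ such that all these terms have norm at most $e^{-c}$ near $z_o$. The ultrametric inequality, applied to the term $J=I$, gives
\[
u\le\max(F,-c)\le H\quad\text{near }z_o .
\]
So $u-H$ has a strictly positive Laplacian and a local maximum at $z_o$, which is impossible.
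\end{proof}

\section{Uniqueness of the limit}\label{s:unique}

\subsection{A common space of solutions}

\begin{lemma}\label{l:orth}
If monomials $f_1,\dots,f_n$ of a chart $U$ are linearly independent over $\kk_0$, then for all $c_i\in\kk$ and $z\in U$ one has $|\sum c_if_i|_z=\max_i|c_i||f_i|_z$.
\end{lemma}

\begin{proof}
Let $f=\sum c_if_i$. Replacing $f_i$ by $f$ multiplies the Wronskian by $c_i$. Hence
\[
|c_i|\,|\Wr(f_1,\dots,f_n)|_z\le|f|_z\prod_{j\ne i}|f_j|_z .
\]
By (A2), $|\Wr(f_1,\dots,f_n)|_z=\prod_j|f_j|_z$.
\end{proof}

For a monomial with exponent $Z$ we have $\log|f|_z=\Re Z(z)$, whatever the sequence. By Lemma~\ref{l:orth}, a nonzero $\kk_0$-combination of monomials is therefore a nonzero meromorphic function of $z$ for all large $s\in\cA$. The quotients of these combinations form a field $\K_0$. By Corollary~\ref{c:laurent} it is the same for all charts, and the vectors $\varphi_a(0)$ span a two-dimensional $\K_0$-space $V_0$. The monodromy matrix $M=\Phi(l,0)$ comes from a deck transformation, so it acts on $V_0$.

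By Lemma~\ref{l:orth} the ring $\kk\otimes_{\kk_0}\K_0$ embeds in the fraction field of $\cO(U)$. Let $\K$ be its fraction field and $V=\K\otimes_{\K_0}V_0$. Through the isomorphism of Lemma~\ref{l:iso}, $\K$ also embeds in the fraction field of $\tilde\cO(U)$. Lemma~\ref{l:orth} shows that the two embeddings induce the same absolute value $|\cdot|_z$ on $\K$ for each $z\notin\cE$. They also give the same value of $|W(v,v')|_z$ for $v,v'\in V$. Both quantities are continuous in $z$.

The time evolution now enters through two families of norms. By \eqref{e:apriori} the entries of $\Phi(P;\cdot)$ lie in $\cO(U)$. For $v\in V$ and $z\notin\cE$ put
\[
\alpha_{P,z}(v)=\|\Phi(P;\cdot)\,v\|_z ,
\]
and define $\tilde\alpha_{P,z}$ in the same way from the second sequence. Since $\det\Phi=1$,
\begin{equation}\label{e:W}
|W(v,v')|_z\le\alpha_{P,z}(v)\,\alpha_{P,z}(v'),
\end{equation}
and likewise for $\tilde\alpha$. So both are norms on $V$ over $(\K,|\cdot|_z)$. They do not depend on the chart. With $\cN=\max(\alpha_{P,z},\tilde\alpha_{P,z})$, define the \emph{discrepancy}
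\[
D_P(z)=\inf_{v,v'}\log\frac{\cN(v)\,\cN(v')}{|W(v,v')|_z}\ge0,
\]
where the infimum is over all bases of $V$.

Suppose that $D_P(z)=0$, and let $v_1,v_2$ come within $\delta$ of the infimum. Cramer's rule and \eqref{e:W} give, for every $v\in V$,
\[
\cN(v)\le e^\delta\max_i\frac{|W(v,v_i)|_z}{\cN(v_i)}\le e^\delta\min\big(\alpha_{P,z}(v),\tilde\alpha_{P,z}(v)\big).
\]
Hence
\begin{equation}\label{e:dual}
D_P(z)=0\quad\Longrightarrow\quad\alpha_{P,z}(v)=\tilde\alpha_{P,z}(v)=\sup_{v'\ne0}\frac{|W(v,v')|_z}{\alpha_{P,z}(v')} .
\end{equation}

\subsection{The discrepancy vanishes}

The function $D_P$ is a determinant over $\K$, while Lemma~\ref{l:two} concerns determinants over $\kk$. We approximate the first by the second.

\begin{theorem}\label{t:sub}
For every $P$, the function $D_P$ is subharmonic in $\C\setminus\cE$.
\end{theorem}

\begin{proof}
It is upper semicontinuous, being an infimum of such functions. Fix a chart $U$ and an edge $ab$, and define the reference norm
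\[
\beta_z(c\varphi_a+c'\varphi_b)=|\lambda_{ab}|_z^{1/2}\max(|c|_z,|c'|_z).
\]
Let $R_N$ be the $\kk$-span of the products of at most $N$ ratios $\lambda_e/\lambda_{e'}$ of edge Wronskians. Up to factors in $\kk_0$ there are finitely many such ratios. So $d_N=\dim R_N$ is finite and is eventually a polynomial in $N$. For a finite-dimensional $\kk$-subspace $E\subset V$, let $\vol_z(E)$ be the logarithm of the ratio of the norms induced by $\cN$ and $\beta_z$ on the top exterior power of $E$. Put
\[
E_N=R_N\varphi_a\oplus R_N\varphi_b,\qquad F_N(z)=\vol_z(E_N)/d_N .
\]
By Lemma~\ref{l:orth}, $E_N$ has a basis of monomial multiples of $\varphi_a,\varphi_b$ that is orthogonal for every $\beta_z$. So the contribution of $\beta_z$ to $F_N$ is harmonic. The contribution of $\cN$ is subharmonic by Lemmas~\ref{l:gram} and~\ref{l:two}. By the ultrametric inequality and \eqref{e:W}, we have $|\log(\cN/\beta_z)|\le C$ on $V\setminus\{0\}$, locally uniformly in $z$. Thus the $F_N$ are subharmonic and locally uniformly bounded. If we show that $F_N(z)\to D_P(z)$ for every $z$, the mean value inequality passes to the limit.

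Fix $z$ and $\delta>0$. Choose $v_1$ at which $\cN/\beta_z$ is within a factor $e^\delta$ of its infimum. After clearing denominators, $v_1\in E_j$ for some $j$. Choose $v_2\in\{\varphi_a,\varphi_b\}$ so that $v_1,v_2$ is $\beta_z$-orthogonal over $\K$. Then $|W(v_1,v_2)|_z=\beta_z(v_1)\beta_z(v_2)$. For $v=c_1v_1+c_2v_2$ we have $\beta_z(v)\ge\beta_z(c_1v_1)$, so $\cN(v)\ge e^{-\delta}\cN(c_1v_1)$ by the choice of $v_1$. It follows that
\[
e^{-\delta}\max_i\cN(c_iv_i)\le\cN(v)\le\max_i\cN(c_iv_i).
\]
Put $\ell=\sum_i\log(\cN(v_i)/\beta_z(v_i))$. The last inequalities give $|D_P(z)-\ell|\le2\delta$. For the subspace $E'=R_{N-j}v_1\oplus R_{N-j}v_2$ of $E_N$ they give $|\vol_z(E')-d_{N-j}\ell|\le2\delta d_{N-j}$. The quotient $E_N/E'$ contributes at most $2C(d_N-d_{N-j})$ in absolute value. Since $d_{N-j}/d_N\to1$, we obtain $\limsup_N|F_N(z)-D_P(z)|\le4\delta$.
\end{proof}

\begin{theorem}\label{t:zero}
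For every $P$, $D_P=0$ in $\C_+\setminus\cE$.
\end{theorem}

\begin{proof}
Lemma~\ref{l:chart}(iii) gives $D_O=0$. By \eqref{e:apriori}, $D_P(z)\le C_P\,\eta(1+|\xi|)$. So $D_P$ is bounded on bounded sets and tends to zero on $\R$. By Theorem~\ref{t:sub} and the maximum principle, it suffices to bound $D_P$ for $|z|>R_o$.

The matrix $M$ is not scalar, so there is $v\in V_0$ with $W(v,Mv)\ne0$. Near a point of $\Omega\setminus\cE$ write $v=c_+\psi_+(O)+c_-\psi_-(O)$ with $c_\pm\in\cO$. By \eqref{e:floq}, $|W(v,Mv)|_z=e^\gamma|c_+c_-|_z$. Hence $\log|c_\pm|_z$ are locally bounded. Put $v_\pm=M^{\pm n}v\in V_0$. Since $\gamma>0$, for large $n$ we have, locally in $z$,
\begin{equation}\label{e:vpm}
\alpha_{P,z}(v_\pm)=e^{n\gamma}|c_\pm|_z\|\psi_\pm(P)\|_z,\qquad
|W(v_+,v_-)|_z=e^{2n\gamma}|c_+c_-|_z .
\end{equation}
The same holds for the second sequence. Taking $P=O$ and using \eqref{e:dual} shows that $|c_\pm|_z=|\tilde c_\pm|_z$. For $|z|>R_o$, Lemma~\ref{l:large}(i) then gives
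\[
\cN(v_\pm)\le e^{n\gamma}|c_\pm|_z\exp\big(\pm\Im(xz+2tz^2)+C(1+|x|+|t|)\big).
\]
Therefore $D_P(z)\le2C(1+|x|+|t|)$.
\end{proof}

\begin{corollary}\label{c:limit}
Statement 1 of Theorem~\ref{t:main} holds along $\cA$. The functions $\Lambda(P,P';z)$ and $\alpha_{P,z}(v)$ are continuous in $z\in\C_+\setminus\cE$.
\end{corollary}

\begin{proof}
We claim that
\begin{equation}\label{e:opnorm}
\|T(P,P')\|_z=\sup_{v\ne0}\alpha_{P',z}(v)/\alpha_{P,z}(v).
\end{equation}
The inequality $\ge$ is clear. For the converse, let $v_1,v_2$ come within $\delta$ of the infimum defining $D_P(z)=0$, and put $v_i(P)=\Phi(P)v_i$. For any $e\in\C^2$,
\[
T(P,P')e=\frac{W(e,v_2(P))\,v_1(P')-W(e,v_1(P))\,v_2(P')}{W(v_1,v_2)} .
\]
So $\|T(P,P')\|_z\le e^\delta\max_i\alpha_{P',z}(v_i)/\alpha_{P,z}(v_i)$, and \eqref{e:opnorm} follows.

By Theorem~\ref{t:zero} and \eqref{e:dual}, the right side of \eqref{e:opnorm} is the same for the two sequences. The family $\Lambda_\ep(P,P';\cdot)$ is precompact in $L^1_{\rm loc}$, and we have shown that any two of its limit points along $\cA$ agree. Finally, $\alpha_{P,z}(v)$ and $\Lambda$ are upper semicontinuous by construction. They are lower semicontinuous by \eqref{e:dual} and \eqref{e:opnorm}, in that order.
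\end{proof}

\section{The mass and momentum densities}\label{s:mass}

The mass of an interval is encoded in the behavior of $G_\ep$ at $z=\infty$. We must show that none of it is lost when $\ep\to0$ is taken first.

\begin{lemma}\label{l:carleman}
For $x<x'$ and $R>0$ one has $\mm_R[G_\ep(x,x',t)]\le\int_x^{x'}|q(y,t)|^2dy$.
\end{lemma}

\begin{proof}
The function $f=e^{isz(x'-x)}T_{11}$ is the reciprocal transmission coefficient of the potential restricted to $[x,x']$. In $\C_+$ we have $0\le G_\ep\le-\ep\log|f|$, and the standard expansion gives $-2\eta\,\ep\log|f(i\eta)|\to\int_x^{x'}|q|^2$ as $\eta\to\infty$. By the Riesz representation, $-\ep\log|f|$ is a positive superposition of Green kernels $\log|(z-\bar w)/(z-w)|$, $w\in\C_+$, and Poisson kernels $\eta/|z-w|^2$, $w\in\R$. Each such kernel $\mathcal G$ satisfies
\[
\mm_R[\mathcal G]=\min(1,R^2/|w|^2)\lim_{\eta\to\infty}2\eta\,\mathcal G(i\eta),
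\]
as one sees from its sine series. The claim follows from Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:main} and~\ref{t:dn}]
By Lemmas~\ref{l:density} and~\ref{l:dn} and Corollary~\ref{c:limit}, only statements 2 and 3 remain. Let $G$ be the limit of $G_\ep$. Since $0\le G_\ep\le\eta(x'-x)$, convergence on arcs gives $\mm_R[G_\ep]\to\mm_R[G]$.

Fix $h\in(0,l)$. The deficits in Lemma~\ref{l:carleman} for $[x,x+h]$ and $[x+h,x+l]$ are nonnegative, and the two masses add up to $\cM$. We apply $\mm_R$ to Lemma~\ref{l:large}(ii), using Fatou's lemma and $\mm_R[\eta/(2|z|^2)]=1$. For large $R$ this yields
\begin{equation}\label{e:CR}
\limsup_{\ep\to0}\ \frac1l\int_0^l\Big|\int_x^{x+h}|q(y,t)|^2dy-\mm_R[G(x,x+h,t)]\Big|\,dx\le\frac CR ,
\end{equation}
with $C$ independent of $t$. Hence $x\mapsto\int_x^{x+h}|q|^2$ is a Cauchy family in $L^1$. A measure on the circle is determined by its convolutions with the indicator functions of intervals. So $|q|^2dx$ has only one weak limit point $\rho_t$, and \eqref{e:CR} gives \eqref{e:rho}. By the equicontinuity in \eqref{e:apriori}, the argument still applies when $t$ is replaced by $t_\ep\to t$. This gives local uniformity.

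Finally, $j=\ep\Im(\bar qq_x)$ satisfies $2j_x=-(|q|^2)_t$. Its integral over a period is conserved and tends to $\int_0^l|q_o|^2S'dx$. Statement 3 follows.
\end{proof}

\section{Long-time behavior for the elliptic potential}\label{s:long}

In this section the data are \eqref{e:dn} and $\cA=\N$. Then $\Omega=\C_+\setminus(0,i]$. The function $\gamma\ge0$ is continuous and subharmonic in $\C_+$, harmonic in $\Omega$, and vanishes exactly on $J=(0,i\sqrt{m'}]$. By the minimum principle, its Riesz measure charges every subinterval of $J$.

For $z\in\Omega$ put
\[
u_\pm(P;z)=\log\|\psi_\pm(P)\|_z,\qquad r(P;z)=u_+(P;z)+u_-(P;z)\ge0 .
\]
These functions are subharmonic, $u_\pm(x+l,t)=u_\pm(x,t)\pm\gamma$, and $r=0$ at $t=0$ by \eqref{e:floq}. From \eqref{e:split},
\begin{equation}\label{e:split0}
0\le\Lambda(P,P')-\max_\pm\big(u_\pm(P')-u_\pm(P)\big)\le r(P).
\end{equation}
The transfer matrix over one period equals $\mu^{-1}$ plus $\mu-\mu^{-1}$ times the projection onto $\psi_+$. Hence
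\begin{equation}\label{e:r}
\gamma+r(x,t)=\Lambda((x,t),(x+l,t))\le l\eta .
\end{equation}
The majorant $l\eta-\gamma$ of $r$ is bounded and tends to zero on $\R$ and at infinity. Let $\bar r(x,t)=\sup_\Omega r(x,t;\cdot)$.

\subsection{The Floquet solutions become transversal}

\begin{lemma}\label{l:r}
For every $x$, $\bar r(x,t)\to0$ as $|t|\to\infty$.
\end{lemma}

\begin{proof}
Work in a small disk $U\subset\Omega$ contained in a chart, and take $c_\pm$, $v_\pm$ as in \eqref{e:vpm}. Then $\alpha_{P,z}(v_+)\alpha_{P,z}(v_-)=e^r|W(v_+,v_-)|_z$. Suppose $r(P;z_o)>0$. Since $D_P=0$, the basis $v_\pm$ is not orthogonal at $z_o$. So there is $c\in\K^\times$ with $\alpha_{P,z}(v_++cv_-)<\alpha_{P,z}(v_+)$ at $z_o$, and by continuity near $z_o$. There $\alpha_{P,z}(v_+)=|c|_z\alpha_{P,z}(v_-)$. By Lemmas~\ref{l:orth} and~\ref{l:dn}, $\partial_z\log|c|_z\in\frac14\cL(z)$ almost everywhere. We conclude that
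\begin{equation}\label{e:lattice}
\partial_z\big(u_+-u_-+\log|c_+|_z-\log|c_-|_z\big)\in\tfrac14\cL(z)\quad\text{almost everywhere on }\{r>0\}.
\end{equation}

We show that this can hold only on a small set when $|t|$ is large. Let $|t_j|\to\infty$. By \eqref{e:apriori} the subharmonic functions $u_\pm(x,t_j)/|t_j|$ are locally bounded, and their sum tends to zero. Along a subsequence, $u_\pm/t_j\to\pm H$ with $H$ harmonic in $\Omega$. Lemma~\ref{l:large}(i) gives $H=\Im(2z^2)+O(1)$ for $|z|>R_o$, so $\partial_zH$ is unbounded at infinity.

The cycles around $[0,m']$ and $[m',1]$ give a basis $\omega_1(z),\omega_2(z)$ of $\frac14\cL(z)$ that is holomorphic in $\Omega$ and bounded at infinity. Write $\partial_zH=\chi_1\omega_1+\chi_2\omega_2$ with real-valued, real-analytic $\chi_1,\chi_2$. One of them, say $\chi_1$, is not constant. So $\nabla\chi_1\ne0$ almost everywhere.

The Riesz measures of $u_\pm$ add up to that of $r$, which is locally bounded uniformly in $t$. On a smaller disk, $u_+-u_-$ is therefore a harmonic function $H_j$ plus a difference of potentials of bounded measures. Along a further subsequence the gradients of the potentials converge in $L^1$, while $H_j/t_j\to2H$ with all derivatives. Let $\theta_j$ be the $\omega_1$-coordinate of the left side of \eqref{e:lattice}. Since $c_\pm$ do not depend on $t$,
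\[
\theta_j=t_j\theta_j^0+\theta_j^1,\qquad\theta_j^0\to2\chi_1\text{ in }C^2_{\rm loc},\qquad\theta_j^1\text{ convergent in }L^1_{\rm loc}.
\]
For each integer $n\ne0$, integration by parts shows that $e^{2\pi int_j\theta_j^0}\to0$ weakly. Hence $e^{2\pi in\theta_j}\to0$ weakly as well. By Weyl's criterion the area of $\{\theta_j\in\Z\}$ tends to zero.

By \eqref{e:lattice}, $r\to0$ in measure on compact subsets of $\Omega$. So the subharmonic functions \eqref{e:r} tend to $\gamma$ in $L^1_{\rm loc}(\C_+)$. Hartogs' lemma and the majorant $l\eta-\gamma$ give $\bar r\to0$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:long}}

Write $z^\sharp=-\bar z$. The next lemma shows that transport across a point $x$ is controlled by $\bar r(x,t)$.

\begin{lemma}\label{l:even}
Let $w_\pm=u_\pm(x,t)-u_\pm(x,0)$. Then $|w_+(z)+w_+(z^\sharp)|\le2\bar r(x,t)$ in $\Omega$.
\end{lemma}

\begin{proof}
We have $w_++w_-=r$, and \eqref{e:split0} gives, for $n\in\Z$,
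\[
L_n:=\Lambda((x,0),(x+nl,t))=\max(w_++n\gamma,\ w_--n\gamma)\quad\text{in }\Omega .
\]
The $L_n$ are subharmonic in $\C_+$ and continuous except possibly at $i$ and $i\sqrt{m'}$, and $|w_\pm|\le L_0$. Near a point where $\gamma>0$ we have $w_\pm=L_{\pm n}-n\gamma$ for large $n$. So $w_\pm$ extend continuously to $\C_+\setminus(J\cup\{i\})$. The function $\bar w(z)=w_+(z)+w_+(z^\sharp)$ is subharmonic in $\Omega$ and tends to zero on $\R$. It is bounded by Lemma~\ref{l:large}(i), because $\Im z^2$ is odd under $\sharp$.

Suppose $\bar w>2\bar r$ at a point of $(i\sqrt{m'},i)$. Then $w_+>\bar r$ and $w_-<0$ nearby. So $w_+=L_0$ there, and $\bar w$ is subharmonic near that point.

Next let $z_o$ be an interior point of the segment $J$. We claim that $\limsup_{z\to z_o}\bar w\le2\bar r$. This is clear if $L_0(z_o)\le\bar r$. Otherwise $L_0>\bar r$ on a disk centered at $z_o$. On each of its two halves, one fixed function among $w_\pm$ equals $L_0$ and the other is negative. Suppose it were the same function on both halves. Then for every $n>0$ one of $L_{\pm n}$ would equal $L_0-n\gamma$ in a neighborhood of the vertical diameter. On that diameter the Riesz measure of $L_0$ would dominate $n$ times that of $\gamma$ for all $n$, which is impossible. So $w_+=L_0$ on one half and $w_+=r-L_0$ on the other, and $\limsup\bar w\le\bar r$.

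Thus $\max(\bar w-2\bar r,0)$, extended by zero to $J$, is bounded and subharmonic in $\C_+$ minus two points. It vanishes by the maximum principle. The same argument applies to $w_-$. The two symmetrized functions have a nonnegative sum, so the lower bound follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:long}]
Fix $x<x'$ and put $g_t=u_+(x',t)-u_+(x,t)$. Then $|g_t|\le\eta(x'-x)$, and $g_0$ is the right side of \eqref{e:long}. By \eqref{e:split0} and Lemma~\ref{l:r}, for $n\in\Z$,
\[
\Lambda((x,t),(x'+nl,t))=|g_t+n\gamma|+o(1)\quad\text{uniformly in }\Omega\text{ as }|t|\to\infty .
\]
The Riesz measures of $u_+(x,t)$ and $u_+(x',t)$ tend to zero locally in $\Omega$, because those of $r$ do. So the $g_t$ are precompact in $L^1_{\rm loc}$ as $|t|\to\infty$, and every limit point $g$ is harmonic in $\Omega$. Each $|g+n\gamma|$ extends subharmonically to $\C_+$.

By Lemma~\ref{l:even}, $f=g-g_0$ is odd under $\sharp$. Hence $|f|\le\eta(x'-x)-g_0$, so $f$ is bounded and tends to zero on $\R$. Near a point of $(i\sqrt{m'},i]$ and for large $n$, the two functions $n\gamma\pm g$ extend subharmonically and have a continuous sum. So $f$ is continuous there, and it vanishes on the imaginary axis above $J$.

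Suppose $c=\sup|f|>0$. By the maximum principle in a quadrant, $\limsup_{z\to z_o}|f|=c$ for some $z_o\in J$. The function
\[
\tfrac12\big(|g(z)|+|g(z^\sharp)|\big)=\max(g_0,|f|)
\]
extends subharmonically to $\C_+$. Since $g_0(z_o)=0$, it has a local maximum $c$ at $z_o$, and so it is constant nearby. Then $|f|=c$ in the whole quadrant, which contradicts the boundary values on $\R$. Hence $f=0$, and \eqref{e:long} follows.

Consequently $\mm_R[G(x,x+h,t)]\to\int_x^{x+h}\dn^2y\,dy$ for every $R>1$. Since \eqref{e:CR} is uniform in $t$, the function $\rho_t([x,x+h])$ has the same limit in $L^1(dx)$. This gives the weak convergence of $\rho_t$.
\end{proof}

\section{Discussion and concluding remarks}

Theorems~\ref{t:main} and~\ref{t:dn} give the existence part of a Lax--Levermore theory for the periodic focusing NLS equation. From the time evolution the proof uses only the Lax pair and the conservation of mass (and of momentum, for statement 3). Analyticity of the data enters only at $t=0$, through Lemma~\ref{l:chart}. This is why the number and the nature of the caustics play no role.

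Three questions remain open. First, for general data we prove convergence only along a set of density one. By the proof of Lemma~\ref{l:dn}, no exceptional set is needed when there is no pole with $d=1$ and, in each chart, the derivatives $Z_e'$ of representatives of the edge orbits satisfy no nontrivial integer relation with coefficient sum zero. We do not know whether the arithmetic of $1/\ep$ can affect the limit in other cases. In particular, we do not claim that the limits for $\dn(x;m)$ in Theorems~\ref{t:main} and~\ref{t:dn} coincide.

Second, our results concern weak limits, and they give no closed formula at finite times. The description of the oscillations on the scale $\ep$ by modulated theta functions, and the growth of their genus with $t$, would require control of subexponential factors.

Third, it is natural to expect Theorem~\ref{t:long} for all real data of finite type, for example $1+c\cos x$. The proof of Lemma~\ref{l:r} uses that the derivatives of the exponents lie in a discrete subgroup of $\C$. For $A\dn(x;m)$ this comes from the elliptic curve \eqref{e:curve}, and a different argument is needed in general.

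\appendix
\section{Appendix: Robinson's asymptotic field}

\begin{proof}[Proof of Lemma~\ref{l:iso}]
The sequences $e^{cs_n}$, $c\in\R$, show that $|\kk^\times|=(0,\infty)$. The roots of monic polynomials with exponentially bounded coefficients are exponentially bounded, so $\kk$ is algebraically closed. It is spherically complete by a theorem of Luxemburg \cite{Lux}. Its residue field contains $\C$ and has the cardinality of the continuum. The same holds for $\tilde\kk$, and by (A1) the two fields induce the same absolute value on $\kk_0$.

Choose elements $a_i\in\kk$ of absolute value one whose residues form a transcendence basis over the residue field of $\kk_0$. Since $\kk_0$ is countable, there are continuum many of them. Choose elements $b_j$ such that the numbers $\log|b_j|$ form a $\Q$-basis of $\R$ modulo the $\Q$-span of $\log|\kk_0^\times|$. Make the same choices in $\tilde\kk$, with the same index sets and with $|\tilde b_j|=|b_j|$.

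The absolute value of a polynomial over $\kk_0$ in the $a_i$ and $b_j$ is the maximum of the absolute values of its terms. So $\kk_0(a,b)$ and $\kk_0(\tilde a,\tilde b)$ are isometrically isomorphic over $\kk_0$. All extensions of an absolute value to an algebraic closure are conjugate. The isomorphism therefore extends isometrically to the algebraic closures of these fields in $\kk$ and $\tilde\kk$. These closures have the same value groups and residue fields as $\kk$ and $\tilde\kk$, which are thus maximal immediate extensions of them. In residue characteristic zero, maximal immediate extensions are unique up to isomorphism \cite[Theorem~5]{Kap}.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BT} M. Bertola and A. Tovbis, Universality for the focusing nonlinear Schr\"odinger equation at the gradient catastrophe point: rational breathers and poles of the tritronqu\'ee solution to Painlev\'e I, \emph{Comm. Pure Appl. Math.} 66 (2013).
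\bibitem{BELOT} G. Biondini, G. A. El, X.-D. Luo, J. Oregero and A. Tovbis, Breather gas fission from elliptic potentials in self-focusing media, arXiv:2407.15758.
\bibitem{BLOT} G. Biondini, X.-D. Luo, J. Oregero and A. Tovbis, Elliptic finite-band potentials of a non-self-adjoint Dirac operator, arXiv:2210.07303.
\bibitem{BO} G. Biondini and J. Oregero, Semiclassical dynamics and coherent soliton condensates in self-focusing nonlinear media with periodic initial conditions, arXiv:2005.12708.
\bibitem{BOT} G. Biondini, J. Oregero and A. Tovbis, On the spectrum of the periodic focusing Zakharov--Shabat operator, \emph{J. Spectr. Theory} 12 (2022).
\bibitem{BE} S. Boucksom and D. Eriksson, Spaces of norms, determinant of cohomology and Fekete points in non-Archimedean geometry, arXiv:1805.01016.
\bibitem{BS} T. Bridgeland and I. Smith, Quadratic differentials as stability conditions, \emph{Publ. Math. IH\'ES} 121 (2015), 155--278.
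\bibitem{CE} T. Congy and G. A. El, Soliton gas resolution and statistics of random wave fields in semiclassical integrable turbulence, arXiv:2605.06306.
\bibitem{Don} S. K. Donaldson, Boundary value problems for Yang--Mills fields, \emph{J. Geom. Phys.} 8 (1992).
\bibitem{ES} A. Eremenko and M. Sodin, The value distribution of meromorphic functions and meromorphic curves from the point of view of potential theory, \emph{St. Petersburg Math. J.} 3 (1992).
\bibitem{GMN} D. Gaiotto, G. W. Moore and A. Neitzke, Wall-crossing, Hitchin systems, and the WKB approximation, \emph{Adv. Math.} 234 (2013).
\bibitem{Ger} P. G\'erard, Remarques sur l'analyse semi-classique de l'\'equation de Schr\"odinger non lin\'eaire, \emph{S\'eminaire EDP, \'Ecole Polytechnique} (1992--93), exp. XIII.
\bibitem{H1} L. H\"ormander, \emph{Notions of Convexity}, Birkh\"auser, 1994.
\bibitem{H2} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators II}, Springer, 1983.
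\bibitem{JM} R. Jenkins and K. D. T.-R. McLaughlin, The semiclassical limit of focusing NLS for a family of non-analytic initial data, arXiv:1106.1699.
\bibitem{JLM} S. Jin, C. D. Levermore and D. W. McLaughlin, The semiclassical limit of the defocusing NLS hierarchy, \emph{Comm. Pure Appl. Math.} 52 (1999).
\bibitem{KMM} S. Kamvissis, K. D. T.-R. McLaughlin and P. D. Miller, \emph{Semiclassical Soliton Ensembles for the Focusing Nonlinear Schr\"odinger Equation}, Princeton University Press, 2003.
\bibitem{KR} S. Kamvissis and E. A. Rakhmanov, Existence and regularity for an energy maximization problem in two dimensions, \emph{J. Math. Phys.} 46 (2005).
\bibitem{Kap} I. Kaplansky, Maximal fields with valuations, \emph{Duke Math. J.} 9 (1942).
\bibitem{KNPS} L. Katzarkov, A. Noll, P. Pandit and C. Simpson, Harmonic maps to buildings and singular perturbation theory, arXiv:1311.7101.
\bibitem{LL} P. D. Lax and C. D. Levermore, The small dispersion limit of the Korteweg--de Vries equation I--III, \emph{Comm. Pure Appl. Math.} 36 (1983).
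\bibitem{Lux} W. A. J. Luxemburg, On a class of valuation fields introduced by A. Robinson, \emph{Israel J. Math.} 25 (1976).
\bibitem{LM} G. D. Lyng and P. D. Miller, The $N$-soliton of the focusing nonlinear Schr\"odinger equation for $N$ large, \emph{Comm. Pure Appl. Math.} 60 (2007).
\bibitem{Par} A. Parreau, Compactification d'espaces de repr\'esentations de groupes de type fini, \emph{Math. Z.} 272 (2012).
\bibitem{Ste} N. Steinmetz, Eine Verallgemeinerung des zweiten Nevanlinnaschen Hauptsatzes, \emph{J. Reine Angew. Math.} 368 (1986).
\bibitem{TVZ} A. Tovbis, S. Venakides and X. Zhou, On semiclassical (zero dispersion limit) solutions of the focusing nonlinear Schr\"odinger equation, \emph{Comm. Pure Appl. Math.} 57 (2004).
\bibitem{TW} A. Tovbis and F. Wang, Recent developments in spectral theory of the focusing NLS soliton and breather gases, arXiv:2203.03566.
\bibitem{Ven} S. Venakides, The zero dispersion limit of the Korteweg--de Vries equation with periodic initial data, \emph{Trans. Amer. Math. Soc.} 301 (1987).
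\bibitem{Was} W. Wasow, \emph{Asymptotic Expansions for Ordinary Differential Equations}, Interscience, 1965.
\end{thebibliography}

\end{document}
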